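\documentclass[10pt]{article}
\usepackage[textwidth=430pt,textheight=630pt]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{THEOREM}
\newtheorem*{thm*}{THEOREM}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\DeclareMathOperator{\Ad}{Ad}
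\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Integrability at the Big Bang:\\ Kasner Asymptotics and Spikes for\\ Wave Maps into Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how Gowdy wave maps into a noncompact symmetric space $G/K$ behave at the singularity, for every such target and for smooth data of any size. At every point of the singularity, every solution converges at a power rate to a Kasner solution. The Kasner velocity is given by a holonomy in the compact dual of $G/K$ together with the Birkhoff index of a loop. Using vesture (dressing) with real poles, we prove that the data whose velocity lies in a given affine Weyl alcove form a submanifold, and we compute its codimension. For an open dense set of periodic data the velocity lies in the fundamental alcove except at finitely many spikes, all with one universal profile. Spikes occur stably if and only if the highest restricted root has multiplicity one. This proves the prediction of cosmological billiards for these models, which include the Gowdy reductions of vacuum gravity in all dimensions and of maximal supergravity.
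\end{abstract}

\section{Introduction}

Vacuum gravity in any dimension, Einstein--Maxwell theory and many supergravities reduce, when the fields depend on two coordinates only, to harmonic maps into noncompact symmetric spaces \cite{BMG}. The reduced equations are completely integrable \cite{BZ,BM}. Beheshti and Tahvildar-Zadeh \cite{BT} set up the Lax system and the method of \emph{vesture}, or dressing, for a broad class of targets. They noted that the framework extends to cosmological wave maps, that inverse scattering for non-solitonic solutions is hard to make explicit, and that dressing with real poles remained to be explored. Here we use inverse scattering and real poles to answer a question about general solutions: \emph{what does the singularity look like?}

In the cosmological case the reduced system is the \emph{Gowdy wave map equation}
\begin{equation}\label{eq:wm}
\nabla_t x_t+\frac1t\,x_t-\nabla_\theta x_\theta=0,\qquad x:(0,\infty)\times\RR\to G/K,
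\end{equation}
and the singularity is at $t=0$. The geodesics $x=g\,t^{-v}K$, with $g\in G$ and \emph{velocity} $v$ in the closed Weyl chamber, are the \emph{Kasner solutions}. The heuristics of Belinski, Khalatnikov and Lifshitz \cite{BKL}, in the billiard form of Damour, Henneaux and Nicolai \cite{DHN}, predict that at each $\theta$ the velocity bounces off a set of walls until it comes to rest. For \eqref{eq:wm} it should come to rest in the fundamental alcove
\[
\cA=\{v:\ 0<\al(v)<1\ \text{ for every positive restricted root }\al\}.
\]
Numerical work \cite{BeM} revealed exceptional points, called \emph{spikes}, where this fails.

Our results can be stated informally as follows.

\begin{thm*}
Let $G/K$ be any irreducible symmetric space of noncompact type. Every smooth solution of \eqref{eq:wm} is asymptotic to a Kasner solution at every point of the singularity. For generic data the velocity lies in $\cA$ except at isolated spikes, which have a universal profile. There is an open set of data with spikes exactly when the highest restricted root has multiplicity one.
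\end{thm*}

The precise statements are Theorems \ref{thm:all}, \ref{thm:strata} and \ref{thm:main}. For reducible targets the equation splits into its factors.

Most earlier work concerns the hyperbolic plane, that is, four-dimensional vacuum gravity. The polarized, linear case is treated in \cite{IM,Yur}. Formal expansions were found in \cite{GM}, and solutions with prescribed asymptotics were constructed in \cite{KR}. Spikes were constructed in \cite{RW,Lim} and their stability was studied numerically in \cite{GW}. Results for large classes of Cauchy data appear in \cite{CC,Li}. Ringstr\"om \cite{R06,R09} proved that the asymptotic speed always exists, and that generic solutions have finitely many non-degenerate spikes. Nungesser and Rendall \cite{NR} transferred this to polarized Einstein--Maxwell fields, which have the same target. Ringstr\"om's proof uses the Gowdy-to-Ernst transformation, a special feature of the hyperbolic plane. For other matter models and higher dimensions there are constructions from data on the singularity \cite{DHRW} and stability theorems near Kasner solutions \cite{FRS}, which need no symmetry. We know of no published description of the generic large solution of \eqref{eq:wm} for any other irreducible target.

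The method is summarized in Figure \ref{fig}. Inside the light cone of a point of the singularity, the Lax connection takes values in a \emph{compact} Lie algebra. Its holonomy $S$ across the cone determines the velocity up to the affine Weyl group. The remaining lattice vector $\mu$ is the Birkhoff index of a loop $M$, and a spike is a point where $M$ leaves the big Birkhoff cell. Dressing with real poles moves $M$ transversally to every Birkhoff stratum, and this decides what is generic.

\begin{figure}[h]
\[
\begin{array}{ccc}
\text{Cauchy data} & \xrightarrow{\quad d\Psi=\Psi A\quad} & S=k_1e^{i\pi h}k_2,\quad M(w)\\[4pt]
\big\downarrow & & \big\downarrow\\[4pt]
x\sim g\,t^{-(h+\mu)}K & \xleftarrow{\ \text{maximum principle}\ } & M=M_+\,w^{\mu}M_-
\end{array}
\]
\caption{Inverse scattering at a point of the singularity}\label{fig}
\end{figure}

Several ingredients are classical. The Lax connection is that of \cite{BZ,BM}. Riemann--Hilbert formulations of the initial value problem go back to \cite{HE}; see also \cite{AG,LM}. Reading exponents off monodromy when two singular points merge is familiar from Jimbo's work on Painlev\'e equations \cite{Jim}. The strata are real forms of those in \cite{PS}, and our infinitesimal dressing is a form of the known hidden symmetry \cite{BM,Sch}. Our contribution is the link between these objects and the limit $t\to0$ of an arbitrary smooth solution.

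Section 2 collects background on symmetric spaces, the Cauchy problem and loop groups. Section 3 proves the three theorems. Section 4 compares them with known results and specializes them to Grassmann manifolds and to higher-dimensional gravity.

\section{Wave Maps, Symmetric Spaces and Loop Groups}

\subsection{Symmetric spaces and their compact duals}

Let $G/K$ be irreducible of noncompact type, with Cartan decomposition $\fg=\fk\oplus\fp$. We take $G$ to be the group of real points of a simply connected complex group $G_\CC\subset SL(n,\CC)$ that is stable under conjugation and transposition. Then $K=G\cap SO(n)$, the elements of $\fp$ are symmetric matrices, and $U=G_\CC\cap SU(n)$ has Lie algebra $\fk\oplus i\fp$.

Let $\fa\subset\fp$ be maximal abelian, with restricted roots $\al$, root spaces $\fg_\al$, multiplicities $m_\al$, centralizer $\fg_0$ and Weyl group $W$. Fix the positive roots, let $N$ be the corresponding nilpotent subgroup, and let $\de$ be the highest root, with coroot $\de^\vee$. Put
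\[
\Lambda=\{\mu\in\fa:\ e^{2\pi i\mu}=I\}.
\]
The \emph{alcoves} are the components of the complement in $\fa$ of the hyperplanes $\al\in\ZZ$. We use the following facts \cite[Ch.~VII, \S\S3 and 8]{Hel}.

\begin{itemize}
\item[(F1)] $\Lambda$ is generated by the coroots, and $W\ltimes\Lambda$ permutes the alcoves simply transitively.
\item[(F2)] Each $S\in U$ equals $k_1e^{i\pi h}k_2$ with $k_1,k_2\in K$ and a unique $h\in\overline\cA$. The map $K\times\cA\times K\to U$ is a submersion.
\item[(F3)] Call $S$ \emph{resonant} if $h\in\p\cA$. The resonant points form a closed subset of $U/K$, covered by countably many smooth images of manifolds of dimension at most $\dim U/K-2$.
\end{itemize}

For $\mu\in\Lambda$ let $\cA_\mu$ be the alcove in the Weyl chamber that is $W$-conjugate to $\cA+\mu$. By (F1), each alcove in the chamber arises from exactly one $\mu$. Define
\begin{equation}\label{eq:ell}
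\ell(\mu)=\sum_{\al>0}m_\al\lfloor\al(v)\rfloor,\qquad v\in\cA_\mu .
\end{equation}
This counts, with multiplicity, the walls between $\cA_\mu$ and $\cA$. The only alcove in the chamber adjacent to $\cA$ is its mirror image in the wall $\de=1$. The mirror image of $h$ is $h+(1-\de(h))\de^\vee$, which is $W$-conjugate to $h-\de^\vee$. Hence
\begin{equation}\label{eq:low}
\ell(\mu)=0\iff\mu=0,\qquad\quad \ell(\mu)=1\iff \mu=-\de^\vee\text{ and }m_\de=1 .
\end{equation}

\subsection{The Cauchy problem}

Write $x=FK$ with $F\in\exp\fp$, and split $F^{-1}dF=Q+P$ into its $\fk$ and $\fp$ parts. The Cauchy data $D=(\log F,P_t)|_{t=1}$ range over the Fr\'echet space $\cD=C^\infty(\RR,\fp\times\fp)$. We write $D^\theta=D(\,\cdot+\theta)$. A \emph{submanifold of codimension} $\ell$ in $\cD$ is a set that is locally the zero set of a smooth map into $\RR^\ell$ with surjective differential.

Put $u_\pm=-t(x_t\pm x_\theta)$. In the coordinates $\tau=-\log t$, $y=\theta/t$, equation \eqref{eq:wm} reads
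\begin{equation}\label{eq:char}
\big(\nabla_\tau+(y\pm1)\nabla_y\big)u_\pm=\tfrac12(u_\mp-u_\pm).
\end{equation}
Integration along characteristics bounds $u_\pm$ on compact sets. As in \cite{Mon}, every $D\in\cD$ therefore has a unique smooth solution on $t>0$, which depends smoothly on $D$.

\begin{lem}\label{lem:bounds}
All covariant derivatives of $u_\pm$ with respect to $\tau$ and $y$, including those of order zero, are bounded in the cone $|\theta|\le t\le1$.
\end{lem}
\begin{proof}
The cone is the strip $\tau\ge0$, $|y|\le1$, and characteristics followed backwards in $\tau$ stay in it. The curvature tensor of the target is parallel. So if $\nabla_y^iu_\pm$ is bounded for $i<j$, then $u^j_\pm=\nabla_y^ju_\pm$ satisfies
\[
\big(\nabla_\tau+(y\pm1)\nabla_y\big)u^j_\pm=-(j+\tfrac12)u^j_\pm+\tfrac12u^j_\mp+e^j_\pm,\qquad |e^j_\pm|\le C_j,\quad C_0=0 .
\]
Thus $n_j(\tau)=\max_{\pm,y}|u_\pm^j|$ obeys
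\[
n_j(\tau)\le e^{-(j+\frac12)\tau}n_j(0)+\int_0^\tau e^{-(j+\frac12)(\tau-\tau')}\big(\tfrac12n_j(\tau')+C_j\big)\,d\tau',
\]
and is bounded by Gronwall's lemma. Derivatives in $\tau$ are then controlled by \eqref{eq:char}.
\end{proof}

\subsection{Real loops and the Birkhoff decomposition}

A matrix function $f(w)$ is called \emph{real} if $f(\bar w)=\overline{f(w)}$. Fix $r>0$. Let $\cL$ be the Banach Lie group of real continuous maps from the annulus $r/2\le|w|\le r$ to $G_\CC$ that are holomorphic in the interior. Let $\cL_+$ be the subgroup of loops extending holomorphically to $|w|<r$, and $\cL_-$ the subgroup of those extending to $r/2<|w|\le\infty$. Put $\cN_+=\{M\in\cL_+:M(0)\in N\}$. The Lie algebras are $\fl,\fl_\pm,\fn_+$. For $\mu\in\Lambda$ and $M\in\cL$ set
\[
\Sigma_\mu=\cN_+\,w^\mu\,\cL_-,\qquad T(M)=\Ad(M^{-1})\fn_++\fl_- .
\]

\begin{lem}\label{lem:birk}
The strata $\Sigma_\mu$, $\mu\in\Lambda$, cover $\cL$.
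\end{lem}
\begin{proof}
We use the Grothendieck--Harder theorem \cite{Har,Ans}: a torsor under a reductive group on the projective line over a field, if trivial at a rational point, is induced from $\mathcal O(1)$ by a cocharacter defined over that field. A loop $M\in\cL$ is the transition function of a holomorphic $G_\CC$-bundle with a real structure. By GAGA this is a torsor on $\mathbb P^1_\RR$, trivial at $0$. Hence $M=M_+w^\mu M_-$ with $M_\pm\in\cL_\pm$ and $\mu\in\Lambda$.

The $b\in G$ with $w^{-\mu}bw^\mu\in\cL_-$ form a parabolic subgroup. By the Bruhat decomposition, $M_+(0)\in Nkb$ for such a $b$ and some $k\in K$ normalizing $\fa$. Then
\[
M=(M_+b^{-1}k^{-1})\;w^{\Ad(k)\mu}\;(k\,w^{-\mu}bw^\mu M_-)\in\Sigma_{\Ad(k)\mu}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:slice}
Let $M_0\in\Sigma_\mu$, $h\in\cA$ and $v=h+\mu$. Let $\fs$ be the sum of the spaces $w^j\fg_\al$ with $1\le j<-\al(v)$, so that $\dim\fs=\ell(\mu)$. Every $M$ near $M_0$ can be written as
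\begin{equation}\label{eq:slice}
M=M_+\,w^\mu e^{\si}M_-,\qquad M_+\in\cN_+,\quad \si\in\fs,\quad M_-\in\cL_-,
\end{equation}
with factors depending smoothly on $M$ and $\si(M_0)=0$. The differential of $\si$ at $M_0$ is onto, with kernel $M_0T(M_0)$. If $\si(M)\ne0$ and $M\in\Sigma_{\mu'}$, then $\ell(\mu')<\ell(\mu)$.
\end{lem}
\begin{proof}
Translating by $\cN_+$ and $\cL_-$, we may assume $M_0=w^\mu$. The space $\Ad(w^{-\mu})\fn_+$ is the closed span of the $w^j\fg_\al$ with $j+\al(v)>0$, where $\al=0$ is allowed. Let $\fn'$ be its part with $j\ge1$. Then $\fl=\fn'\oplus\fs\oplus\fl_-$ and $T(w^\mu)=\fn'\oplus\fl_-$. So $(a,\si,b)\mapsto w^\mu e^ae^\si e^b$ is a local diffeomorphism. This proves all but the last claim, and shows that $T$ has codimension $\ell(\mu)$ along $\Sigma_\mu$.

For the last claim it suffices to take $M=w^\mu e^\si$ with $\si\neq0$ small. By the local diffeomorphism, $T(M)$ and the left-translated tangent space of $w^\mu e^{\fs}$ together span $\fl$. We show that they intersect nontrivially. Consider the curve $\lambda\mapsto\lambda^hM(\lambda w)\lambda^{-v}$ near $\lambda=1$. It stays in $w^\mu e^\fs$, and multiplies the components of $\si$ by $\lambda^{j+\al(v)}$, so its velocity is nonzero. Now write $M=M_+'w^{\mu'}M_-'$. As $M$ is a Laurent polynomial, both factors extend holomorphically to $\CC\setminus\{0\}$. The curve equals
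\[
\big(\lambda^hM_+'(\lambda w)\lambda^{-h}\big)\;w^{\mu'}\;\big(\lambda^{h+\mu'}M'_-(\lambda w)\lambda^{-v}\big),
\]
so its velocity lies in $MT(M)$. Therefore $\ell(\mu')=\operatorname{codim}T(M)<\dim\fs$.
\end{proof}

\section{Integrability at the singularity}

By translation invariance it is enough to study the point $\theta=0$ of the singularity. Other points are reached by replacing $D$ with $D^\theta$.

\subsection{The Lax system}

For $p=(t,\theta)$ put $\xi=\theta-t$ and $\eta=\theta+t$, and call $I_p=[\xi,\eta]$ the \emph{cut} of $p$. For a spectral parameter $w\notin I_p$ define
\[
\varrho=\sqrt{(w-\xi)(w-\eta)},\qquad s=\frac{w-\xi}{\varrho}=\frac{\varrho}{w-\eta},\qquad \zeta=\frac{w-\theta+\varrho}{t},
\]
with $\varrho\sim w$ at infinity. The variables $w$ and $\zeta$ play the roles of $\varpi$ and $\lambda$ in \cite{BT}. On the cut we take boundary values from above; there $s$ is imaginary and $|\zeta|=1$. Powers of $w$ and $\zeta$ are taken with argument in $[0,\pi]$. The Lax connection is
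\begin{equation}\label{eq:lax}
A=Q+s\,P_\eta\,d\eta+s^{-1}P_\xi\,d\xi .
\end{equation}
Write $\nabla=d+\ad Q$. Using the Maurer--Cartan equations and $\p_\xi s=\p_\eta s^{-1}=-(s-s^{-1})/4t$, one finds
\[
dA+A\wedge A=(s-s^{-1})\Big(\nabla_\xi P_\eta-\frac{P_\eta-P_\xi}{4t}\Big)d\xi\wedge d\eta .
\]
Thus $A$ is flat for all $w$ exactly when \eqref{eq:wm} holds. Fix the base point $o=(1,-3)$. For $\operatorname{Im}w>0$ let $\Psi(p,w)\in G_\CC$ solve
\[
d\Psi=\Psi A,\qquad \Psi(o,w)=F(o).
\]
Then $\Psi$ is holomorphic in $w$, and $\Psi(p,\infty)=F(p)$.

We integrate along horizontal and vertical segments. On these, $s^{\pm1}$ have at worst inverse square root singularities, and depend continuously in $L^1$ on $w$ in the closed upper half-plane. Hence $\Psi(p,\cdot)$ extends continuously to real $w$, remains independent of the path, and depends smoothly on $D$ in the supremum norm. If $I_p\subset I_{p'}$, integration along the straight segment from $p$ to $p'$ shows that
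\begin{equation}\label{eq:ratio}
\Psi(p,w)^{-1}\Psi(p',w)\ \text{ extends to a real holomorphic function on }\overline\CC\setminus I_{p'} .
\end{equation}

\subsection{Reality conditions and the scattering matrix}

For real $w>-2$ let $c_\pm(w)=\Psi((1,w\pm1),w)$. These are the values of $\Psi$ on the two edges of the cone $|\theta-w|\le t$. The substitution $\theta=w-1-(w+2)\lambda^2$ removes the singularity from the equation for $c_-$, so $c_-$ is smooth in $(w,D)$. Across the cone, the substitution $\theta=w-\cos\varphi$ gives $c_+=c_-S$, where $S(w)=\Phi(\pi)$ and
\begin{equation}\label{eq:S}
\Phi^{-1}\frac{d\Phi}{d\varphi}=\big[\sin\varphi\;Q_\theta-i\,(P_t+\cos\varphi\;P_\theta)\big](1,w-\cos\varphi),\qquad\Phi(0)=I .
\end{equation}
The \emph{scattering matrix} $S(w)$ lies in the compact group $U$ and is smooth in $(w,D)$. Formula \eqref{eq:S} defines it for all real $w$.

For real $w$, the connection takes values in $\fg$ outside the cone and in $\fk\oplus i\fp$ inside it. For $t\le1$ and $w>-2$ this gives the reality conditions
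\begin{equation}\label{eq:real}
\Psi(p,w)\in
\begin{cases}
G, & w>\eta,\\
c_-(w)\,U, & w\in I_p,\\
c_+(w)\,G, & w<\xi .
\end{cases}
\end{equation}

\begin{defn}
Let $h(\theta)\in\overline\cA$ be determined by $S(\theta)\in Ke^{i\pi h(\theta)}K$. The data $D$ are \emph{non-resonant} if $h(0)\in\cA$.
\end{defn}

From now on we write $h=h(0)$, $S(0)=k_1e^{i\pi h}k_2$ and $c=c_-(0)k_1\in G$. Near non-resonant data, (F2) lets us choose $k_1,h,k_2$ smoothly in $D$.

\subsection{The scattering loop}

As $p$ tends to the origin, the cut shrinks to the point $w=0$. We first solve the limiting form of \eqref{eq:real} near that point.

\begin{lem}\label{lem:local}
There are $r,\ep\in(0,1)$ and a continuous map $Z$ from the half-disc $\{|w|\le r,\ \operatorname{Im}w\ge0\}$ to $G_\CC$, holomorphic in the interior, such that $Z=c+O(|w|^\ep)$ and $Y_0=Z\,w^h$ satisfies
\begin{equation}\label{eq:Y0}
Y_0(w)\in G\quad(w>0),\qquad Y_0(w)\in c_+(w)\,G\quad(w<0).
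\end{equation}
Near non-resonant data, $r$, $\ep$ and the implied constant can be fixed, and $Z$ depends smoothly on $D$ in the supremum norm.
\end{lem}
\begin{proof}
The function $Z_0(w)=c_+(\min(\operatorname{Re}w,0))\,k_2^{-1}e^{-i\pi h}$ is Lipschitz and equals $c$ for $\operatorname{Re}w\ge0$. So $B=Z_0^{-1}\bar\p Z_0$ is bounded. We look for $Z=Z_0e^f$. Conditions \eqref{eq:Y0} hold if
\begin{equation}\label{eq:fbc}
\Ad(w^{-h})f(w)\in\fg\qquad\text{for real }w\neq0,
\end{equation}
and $Z$ is holomorphic if $\mathcal J(f)\bar\p f=-B$, where $\mathcal J(f)=(e^{\ad f}-1)/\ad f$.

We construct a right inverse $\mathcal T$ of $\bar\p$ that respects \eqref{eq:fbc}. Let $\psi$ be bounded on the half-disc with values in $\fg_\al\otimes\CC$, where $\al=0$ is allowed. Let $\nu\in[0,1)$ be the fractional part of $\al(h)$. Extend $w^{-\nu}\psi$ to a real function on the disc. It lies in $L^q$ for some $q>2$, because $\nu<1$. Its Cauchy transform $\Gamma$ is therefore real and H\"older continuous with exponent $1-2/q$. Set
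\[
\mathcal T\psi=w^\nu\big(\Gamma(w)-\Gamma(0)\big).
\]
Summing over $\al$ gives an operator with $\bar\p\,\mathcal T\psi=\psi$, whose values satisfy \eqref{eq:fbc}, and with $|\mathcal T\psi|\le C|w|^\ep\|\psi\|_\infty$. Here $C$ and $\ep$ do not depend on $r\le1$.

For small $r$, the map $\psi\mapsto-\mathcal J(\mathcal T\psi)^{-1}B$ is a contraction on the ball $\|\psi\|_\infty\le2\|B\|_\infty+1$. Its fixed point gives $f=\mathcal T\psi$.

For $h\in\cA$, each $\nu$ is either identically zero or a smooth function of $h$ with values in $(0,1)$. Differentiation in $\nu$ only produces powers of $\log w$, so $\mathcal T:L^\infty\to C^0$ is smooth in $h$. Also $B\in L^\infty$ is smooth in $D$. The last claim now follows from the implicit function theorem.
\end{proof}

Let $p_1=(r/4,0)$. By \eqref{eq:real} and \eqref{eq:Y0}, the function
\begin{equation}\label{eq:M}
M(w)=Y_0(w)^{-1}\Psi(p_1,w)
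\end{equation}
lies in $G$ for real $w$ with $r/2\le|w|\le r$. By reflection it extends to an element of $\cL$, which we call the \emph{scattering loop}. Near non-resonant data it depends smoothly on $D$, and only on the restriction of $D$ to $[-3,3]$.

\subsection{Inverse scattering: every solution is asymptotically Kasner}

The next lemma recovers the wave map from the loop. It works because the middle condition in \eqref{eq:real} involves a compact group.

\begin{lem}\label{lem:max}
Suppose that $M=M'M_-$, where $M_-\in\cL_-$ and $M'$ extends holomorphically to $0<|w|<r$. Let $p=(t,\theta)$ with $|\theta|\le t\le r/8$. Let $H:\overline\CC\setminus I_p\to G_\CC$ be real and holomorphic, and suppose that on the half-disc
\[
Y_0M'H=c\,\big(I+O(|w|^\ep)\big)\,V,
\]
where both factors are continuous and $V$ is unitary on $I_p$. Then
\[
\dist\big(x(p),\;g_1H(\infty)K\big)\le Ct^\ep,\qquad g_1=F(p_1)M_-(\infty)^{-1}\in G .
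\]
The constant $C$ depends only on $c_-$ and on the implied constant above.
\end{lem}
\begin{proof}
On the upper half-plane define $Y=Y_0M'$ for $|w|\le r$ and $Y=\Psi(p_1,\cdot)M_-^{-1}$ for $|w|\ge r/2$. The two definitions agree by \eqref{eq:M}. Put $R=\Psi(p,\cdot)^{-1}YH$, and note that $0\in I_p\subset[-2t,2t]\subset I_{p_1}$.

For real $w\notin I_p$ we have $R(w)\in G$. This follows from \eqref{eq:real} and \eqref{eq:Y0} if $|w|\le r$, and from \eqref{eq:ratio} otherwise. By reflection and \eqref{eq:ratio}, $R$ is holomorphic on $\overline\CC\setminus I_p$. Its operator norm is subharmonic there and extends continuously to the cut. On the cut, \eqref{eq:real} and $c_-(0)^{-1}c\in K$ give
\[
\|R\|=\big\|c_-(w)^{-1}c\,(I+O(|w|^\ep))\big\|\le1+Ct^\ep .
\]
By the maximum principle the same bound holds for $R(\infty)=F(p)^{-1}g_1H(\infty)$. This matrix has determinant one, so all its singular values are $1+O(t^\ep)$. That is the assertion.
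\end{proof}

\begin{thm}\label{thm:all}
Let $x$ be any smooth solution of \eqref{eq:wm} and let $\theta_0\in\RR$. There are a unique $v=v(\theta_0)$ in the closed Weyl chamber, an element $g\in G$ and $\ep>0$ such that
\begin{equation}\label{eq:kasner}
\dist\big(x(t,\theta),\;g\,t^{-v}K\big)=O(t^\ep)\qquad\text{for }|\theta-\theta_0|\le t\to0 .
\end{equation}
In normal coordinates centered on the geodesic, the same estimate holds for all derivatives with respect to $t\p_t$ and $t\p_\theta$. If the scattering loop of $D^{\theta_0}$ lies in $\Sigma_\mu$, then
\begin{equation}\label{eq:formula}
v(\theta_0)\in W\cdot\big(h(\theta_0)+\mu\big).
\end{equation}
\end{thm}
\begin{proof}
Take $\theta_0=0$. By Lemma \ref{lem:birk}, $M=M_+w^\mu M_-$ with $M_+\in\cN_+$. Put $v=h+\mu$.

Near $0$ we have $M_+=M_+(0)\exp(wX+O(w^2))$ with $M_+(0)\in N$ and $X\in\fg$. The operator $\Ad(w^h)$ multiplies $\fg_\al$ by $w^{\al(h)}$, and $0\le\al(h)\le1$ for $\al>0$. After decreasing $\ep$, it follows that
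\[
w^hM_+w^{-h}=l+O(|w|^\ep).
\]
Here $l$ is a product of exponentials of sums of real root vectors with $\al(h)\in\{0,-1\}$. In the non-resonant case $l=I$.

In general, $l$ lies in the connected subgroup of $G$ with Lie algebra $\fg_0\oplus\bigoplus_{\al(h)\in\ZZ}\fg_\al$. This subgroup is reductive and stable under transposition, and its roots take integer values on $v$. Take its Iwasawa decomposition for a positive system on which $\al(v)\ge0$. This gives $l=kb$ with $k\in K$ and with $b_-=w^{-v}bw^v$ polynomial in $1/w$. Now set $M'=M_+w^\mu b_-^{-1}$, so that $M=M'\,(b_-M_-)$ and
\[
Y_0M'=c\,\big(I+O(|w|^\ep)\big)\,k\,w^v .
\]

Since $0\in I_p$, the function $\zeta/w$ is holomorphic and zero-free on the simply connected domain $\overline\CC\setminus I_p$, with value $2/t$ at infinity. Lemma \ref{lem:max} applies with $H=(\zeta/w)^v$ and $V=k\zeta^v$. It gives \eqref{eq:kasner} with $g=g_12^v$. Absorbing an element of $W$ into $g$ moves $v$ into the closed chamber. There $v$ is unique, since geodesic rays at bounded distance have the same speed and type.

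Finally, consider the rectangles $[\tau,\tau+1]\times[-1,1]$ in the coordinates of Lemma \ref{lem:bounds}. On each of them, $x$ and the geodesic have uniformly bounded derivatives of all orders and differ by $O(t^\ep)$. By interpolation they differ by $O(t^{\ep/2})$ in every $C^j$ norm. Replace $\ep$ by $\ep/2$.
\end{proof}

In particular $S(\theta)S(\theta)^T$ is conjugate to $e^{2\pi iv(\theta)}$. By (F1), for non-resonant data the index $\mu$ is determined by the condition $v(0)\in\cA_\mu$. It is therefore independent of the choices made in constructing $M$.

\subsection{Vesture with real poles}

We now show that the scattering loop can be moved off its stratum in every direction. Only the first variation of the dressing is needed. A dot denotes the derivative along a one-parameter family of data.

\begin{prop}\label{prop:vest}
Let $D$ be non-resonant. There is a finite-dimensional space of variations $\dot D$, supported in $[-4,4]$, for which the elements $M^{-1}\dot M$ together with $T(M)$ span $\fl$.
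\end{prop}
\begin{proof}
\emph{The dressing.} Choose a real pole $w_*>5$ and an element $\Xi_0\in\fg$. In the region $\eta<w_*$ put
\[
\Xi=\Psi(\cdot,w_*)^{-1}\,\Xi_0\,\Psi(\cdot,w_*)=\Xi_\fk+\Xi_\fp,\qquad
\chi=\frac{1}{w-w_*}\Big(\Xi_\fk+\frac{\varrho}{\varrho_*}\,\Xi_\fp\Big),
\]
where a star denotes evaluation at $w_*$. We have $\nabla_\eta\Xi_\fk=-s_*[P_\eta,\Xi_\fp]$ and $\nabla_\eta\Xi_\fp=-s_*[P_\eta,\Xi_\fk]$. Using $s\varrho=w-\xi$ and $\varrho=s(w-\eta)$, we obtain
\[
\p_\eta\chi+[A_\eta,\chi]=\frac{[P_\eta,\Xi_\fp]}{\varrho_*}+\frac{s}{w_*-\eta}\Big(\frac{\Xi_\fp}{2\varrho_*}-[P_\eta,\Xi_\fk]\Big).
\]
The same formula holds with $(\xi,s^{-1})$ in place of $(\eta,s)$. So the infinitesimal gauge transformation $\dot A=d\chi+[A,\chi]$ preserves the form \eqref{eq:lax}. It also preserves flatness. Hence $\dot F=F\chi|_{w=\infty}$ solves the linearization of \eqref{eq:wm}. We add to $\chi$ a $\fk$-valued function independent of $w$, chosen to make $\dot F$ tangent to $\exp\fp$. This preserves the properties just found.

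Let $\dot D$ be the Cauchy data of $\dot F$, multiplied by a cutoff that equals one on $[-3,3]$ and is supported in $[-4,4]$. By uniqueness for the linearized equation, it induces the variation $\dot F$ in the region $t\le1$, $|\theta|\le2+t$. There $\dot\Psi$ and $\Psi\chi$ solve the same inhomogeneous linear system, so
\[
\dot\Psi=\Psi\chi-\Theta(w)\Psi
\]
with $\Theta$ independent of $p$. Evaluation at $o$ shows that $\Theta$ is holomorphic for $|w|<2$.

\emph{The effect on the loop.} Differentiating \eqref{eq:M} gives
\begin{equation}\label{eq:Mdot}
M^{-1}\dot M=\chi(p_1,\cdot)-\Ad(M^{-1})\beta,\qquad\beta=Y_0^{-1}(\dot Y_0+\Theta Y_0).
\end{equation}
The same identity holds with any $p=(t,0)$, $t<r$, in place of $p_1$. For real $w$ with $t<|w|\le r$ we have $Y_0^{-1}\Psi(p,w)\in G$ along the whole family, and $\chi(p,w)\in\fg$. Hence $\beta(w)\in\fg$ for all real $w\ne0$, and $\beta$ extends holomorphically to the punctured disc. Moreover
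\[
\Ad(w^h)\beta=Z^{-1}(\dot Z+\Theta Z)+\dot h\log w=O(|\log|w||)\qquad(w\to0).
\]
Since $0<\al(h)<1$ for $\al>0$, every component of $\beta$ is holomorphic at $0$, and the components along negative roots vanish there. Thus $\beta\in\fn_++\fg_0$.

Write $M=M_+w^\mu M_-$ and let $X\in\fg_0$. Then $X-\Ad(M_+)X\in\fn_+$ and $\Ad(M^{-1}M_+)X=\Ad(M_-^{-1})X\in\fl_-$. It follows that $\Ad(M^{-1})\beta\in T(M)$. The only singularity of $\chi(p_1,\cdot)$ on $\overline\CC\setminus I_{p_1}$ is a simple pole at $w_*$, so \eqref{eq:Mdot} becomes
\[
M^{-1}\dot M\equiv\frac{\Xi(p_1)}{w-w_*}\pmod{T(M)} .
\]

\emph{Spanning.} Both $\Xi(p_1)\in\fg$ and $w_*>5$ are arbitrary. Expanding in $1/w_*$, we see that the closed span of the right-hand sides contains all $\fg$-valued polynomials, and hence $\fl_+$. By Lemma \ref{lem:slice}, $T(M)$ is closed and of finite codimension. It contains $\fl_-$, so finitely many of these variations suffice.
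\end{proof}

\begin{thm}\label{thm:strata}
For every $\mu\in\Lambda$, the set $\cD_\mu$ of data with $v(0)\in\cA_\mu$ is a nonempty submanifold of $\cD$ of codimension
\[
\ell(\mu)=\sum_{\al>0}m_\al\lfloor\al(v)\rfloor,\qquad v\in\cA_\mu.
\]
\end{thm}
\begin{proof}
By Theorem \ref{thm:all}, $\cD_\mu$ consists of the non-resonant data with $M\in\Sigma_\mu$. By Lemma \ref{lem:slice} it is locally the zero set of the smooth map $\si[D]:=\si(M)\in\fs$. This map has surjective differential by Proposition \ref{prop:vest}. The set contains the data of $t^{-v}K$ for each $v\in\cA_\mu$.
\end{proof}

\subsection{Algebraic solution at a spike}

By \eqref{eq:low} there are at most two strata of codimension less than two. Near these we can describe the solution uniformly in $\theta$.

\begin{prop}\label{prop:profile}
{\rm(a)} If $D^{\theta_0}\in\cD_0$, there are $\ep>0$ and a smooth $G$-valued function $g$ such that, uniformly for $\theta$ near $\theta_0$,
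\begin{equation}\label{eq:quiet}
\dist\big(x(t,\theta),\;g(\theta)\,t^{-h(\theta)}K\big)=O(t^\ep).
\end{equation}
{\rm(b)} If $m_\de=1$ and $D^{\theta_0}\in\cD_{-\de^\vee}$, there are $\ep>0$, a smooth $G$-valued function $g$ and a smooth real function $\si$ with $\si(\theta_0)=0$ such that, uniformly for $\theta$ near $\theta_0$,
\begin{equation}\label{eq:spike}
\dist\Big(x(t,\theta),\;g(\theta)\,t^{-h(\theta)}\big(\si(\theta)^2+t^{\,2-2\de(h(\theta))}\big)^{-\de^\vee/2}K\Big)=O(t^\ep).
\end{equation}
Moreover $\si'(\theta_0)\neq0$ if the curve $\theta\mapsto D^\theta$ is transversal to $\cD_{-\de^\vee}$ at $\theta_0$.
\end{prop}
\begin{proof}
We apply Lemma \ref{lem:max} to $D^\theta$ at the point $p=(t,0)$. The factors in \eqref{eq:slice} are smooth in $\theta$. Hence $g_1$ is smooth, and the estimate $Y_0M_+=c\,(I+O(|w|^\ep))\,w^h$ is uniform. In case (a) we have $\fs=0$, and we take $M'=M_+$ and $H=(\zeta/w)^h$.

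In case (b) put $v=h-\de^\vee$ and $b=1-\de(h)$. Choose $E\in\fg_\de$ with $[E,E^T]=\de^\vee$. Then $\fs=\RR\,wE$, and we write its elements as $\si wE$ with $\si\in\RR$. With $M'=M_+w^{-\de^\vee}e^{\si wE}$ we have
\[
Y_0M'=c\,\big(I+O(|w|^\ep)\big)\,w^ve^{\si wE}.
\]
Let $\omega=\zeta/w=2/t+O(w^{-2})$. For a real angle $\vartheta$ define
\[
\Pi=\exp\big(\vartheta(\zeta E-\zeta^{-1}E^T)\big),\qquad H=e^{-\si wE}\,\omega^v\,\Pi,\qquad V=\zeta^v\,\Pi .
\]
Then $V$ is unitary on the cut, and $H$ is real and holomorphic on $\CC\setminus I_p$. It remains to choose $\vartheta$ so that $H$ is regular at infinity. Since $-\de(v)=1+b$, a computation in the copy of $SL(2,\CC)$ generated by $E$ and $E^T$ gives
\[
\omega^{-v}H=
\begin{pmatrix}
\cos\vartheta+\si\omega^b\sin\vartheta & \zeta\,(\sin\vartheta-\si\omega^b\cos\vartheta)\\
-\zeta^{-1}\sin\vartheta & \cos\vartheta
\end{pmatrix}.
\]
Choose $|\vartheta|<\pi/2$ with $\tan\vartheta=\si(2/t)^b$. The off-diagonal entries then vanish at infinity, and
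\[
H(\infty)=(2/t)^v(\cos\vartheta)^{-\de^\vee}=(2/t)^{\,h-\de(h)\de^\vee}\big(\si^2+(t/2)^{2b}\big)^{\de^\vee/2}.
\]
The reflection in $\de$ sends $h-\de(h)\de^\vee$ to $h$ and $\de^\vee$ to $-\de^\vee$. Absorbing this reflection and the powers of $2$ into $g$, and replacing $\si$ by $2^b\si$, we obtain \eqref{eq:spike}. The function $\si(\theta)$ is a positive multiple of $\si[D^\theta]$, which proves the last claim.
\end{proof}

\subsection{Generic data}

Call $D$ \emph{simple} if either $D\in\cD_0$, or $m_\de=1$ and the curve $\theta\mapsto D^\theta$ crosses the hypersurface $\cD_{-\de^\vee}$ transversally at $\theta=0$. By Lemma \ref{lem:slice} and \eqref{eq:low}, the simple data form an open set.

For spatially compact spacetimes the data are periodic in $\theta$, and Einstein's equations impose the momentum constraint
\begin{equation}\label{eq:mom}
\oint\langle x_t,x_\theta\rangle\,d\theta=0 .
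\end{equation}

\begin{prop}\label{prop:generic}
Let $J$ be a compact interval. The data such that $D^\theta$ is simple for all $\theta\in J$ are open and dense in $\cD$. The same holds, with $J=\RR$, among data of a given period, with or without the constraint \eqref{eq:mom}.
\end{prop}
\begin{proof}
Openness follows from compactness. We prove density in three steps.

\emph{Removing resonances.} A variation of $P_t$ in \eqref{eq:S} gives
\[
S^{-1}\dot S=-i\int_0^\pi\Ad\big(S^{-1}\Phi(\varphi)\big)\dot P_t\,d\varphi .
\]
By concentrating $\dot P_t$ near $\varphi=\pi$ we can approximate any element of $i\fp$. So $D\mapsto S(\theta)K\in U/K$ is a submersion for each $\theta$. By compactness, there is a small ball $\cV$ in a finite-dimensional subspace of $\cD$ such that $(\theta,e)\mapsto S_{D+e}(\theta)K$ is a submersion along $J\times\cV$. By (F3), the resonant pairs $(\theta,e)$ are covered by countably many smooth images of manifolds of dimension at most $\dim\cV-1$. Their projection to $\cV$ has measure zero. We may therefore assume that $D^\theta$ is non-resonant for all $\theta\in J$.

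\emph{Transversality.} The conclusion of Proposition \ref{prop:vest} says that the operator
\[
(a,b,\dot D)\mapsto\Ad(M^{-1})a+b+M^{-1}\dot M,\qquad a\in\fn_+,\quad b\in\fl_-,
\]
is onto. This is an open condition. By compactness there is a finite-dimensional ball $\cV$ such that $(\theta,e)\mapsto(D+e)^\theta$ is non-resonant and transversal to every $\cD_\mu$ along $J\times\cV$. By Sard's theorem, for almost every $e$ the curve $\theta\mapsto(D+e)^\theta$ is transversal to all these countably many submanifolds. It then misses those of codimension at least two. By \eqref{eq:low} it consists of simple data.

\emph{Periodic data.} The evolution between two slices and the scaling $(t,\theta)\mapsto(\lambda t,\lambda\theta)$ are diffeomorphisms of $\cD$ that preserve simplicity and \eqref{eq:mom}. We may thus assume that the period is large. Cover the circle by finitely many intervals $J$ of length one. A finite intersection of open dense sets is dense, so it suffices to treat one $J$. Only the data on $J+[-3,3]$ matter for $J$. Hence the perturbation can be cut off near that interval and continued periodically.

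To restore \eqref{eq:mom}, use global coordinates $x^i$ on $G/K$ and the momenta $\pi_i=\langle x_t,\p_i\rangle$. The constraint reads $\oint\pi_ix^i_\theta\,d\theta=0$. Let $\phi\not\equiv0$ be a bump function supported away from the perturbed interval. Add $\lambda\phi$ to $x^1$ and $\lambda'\phi_\theta$ to $\pi_1$. The integral changes by
\[
a\lambda+a'\lambda'+\lambda\lambda'\oint\phi_\theta^2\,d\theta,
\]
where $a$ and $a'$ depend only on the original data. This polynomial maps every neighborhood of $(0,0)$ onto a neighborhood of $0$, so a small error can be cancelled by a small correction.
\end{proof}

We can now state and prove the main result.

\begin{thm}\label{thm:main}
Let $G/K$ be an irreducible symmetric space of noncompact type. Consider smooth Cauchy data for \eqref{eq:wm} on a circle, with or without the constraint \eqref{eq:mom}. There is an open dense set of such data, in the $C^\infty$ topology, for which the following hold.
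\begin{enumerate}
\item[\rm(i)] The function $h(\theta)$ computed from \eqref{eq:S} is smooth and takes values in the open alcove $\cA$.
\item[\rm(ii)] Outside a finite set of points, the spikes, $v(\theta)=h(\theta)$ and \eqref{eq:quiet} holds locally uniformly.
\item[\rm(iii)] Near each spike $\theta_0$ the solution has the profile \eqref{eq:spike}, with $\si(\theta_0)=0\ne\si'(\theta_0)$. The velocity $v(\theta_0)$ is the reflection of $h(\theta_0)$ in the wall $\de=1$.
\item[\rm(iv)] If $m_\de>1$, there are no spikes.
\end{enumerate}
If $m_\de=1$, then spikes are present for a nonempty open set of data. The same statements hold over any compact interval for data on the line.
\end{thm}
\begin{proof}
Take the open dense set of Proposition \ref{prop:generic}. The points $\theta$ with $D^\theta\notin\cD_0$ form a closed set, and by transversality they are isolated. So there are finitely many, and there are none if $m_\de>1$. Statements (i)--(iv) now follow from Theorem \ref{thm:all} and Proposition \ref{prop:profile}.

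Suppose that $m_\de=1$. Let $D_0$ be the data of $t^{-v}K$ with $v\in\cA_{-\de^\vee}$. They are translation invariant. The differential of $D\mapsto\si[D]$ at $D_0$ is a nonzero distribution of compact support. The differential of $D\mapsto\si[D^1]$ is its translate, which has a different support. So the two are linearly independent. Hence there are arbitrarily small perturbations $D$ of $D_0$, supported in a fixed interval, with $\si[D]\,\si[D^1]<0$. As before, we may assume the period large, make the perturbation periodic and restore \eqref{eq:mom}.

The inequality is an open condition. It forces $\si[D^\theta]=0$ for some $\theta\in(0,1)$, and at that point $v(\theta)\notin\cA$.
\end{proof}

\section{Applications: The Generic Singularity}

\subsection{Comparison with known results}

Let $G=SL(2,\RR)$ and write $\mathsf v=\de(v)$. This is the usual asymptotic speed of a vacuum Gowdy spacetime. The alcove is $0<\mathsf v<1$, and $m_\de=1$. Theorem \ref{thm:main} gives finitely many spikes, with $1<\mathsf v<2$, in agreement with \cite{R09}. The ``false spikes'' of that theory come from coordinates on the target and do not appear here. Formula \eqref{eq:spike} reproduces the profile of \cite{RW}. Theorem \ref{thm:strata} says that $j<\mathsf v<j+1$ occurs in codimension exactly $j$, which accounts for the instability of the fast spikes observed in \cite{GW}.

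Formula \eqref{eq:formula} becomes $2\cos\pi\mathsf v=\tr SS^T$, and it can be checked on a single bounce. In the standard Gowdy variables, with target metric $d\mathsf P^2+e^{2\mathsf P}d\mathsf Q^2$, take the data $\mathsf P=0$, $\mathsf P_t=-a$, $\mathsf Q=b\theta$, $\mathsf Q_t=0$, with $b\neq0$. Put $\omega^2=(a-1)^2+b^2$. With a triangular lift $F$, equation \eqref{eq:S} has constant coefficients in a rotating frame, and gives $\tr SS^T=2\cos\pi(1-\omega)$. On the other hand, the field equations conserve $(\mathsf P_\tau-1)^2+b^2t^2e^{2\mathsf P}=\omega^2$, and $\mathsf P_\tau$ decreases to $1-\omega$. The two answers agree.

\subsection{Noncompact Grassmann manifolds and other targets}

Consider the spaces $SU(p,q)/S(U(p)\times U(q))$, $p\ge q$, studied in \cite{BT}. The case $(p,q)=(2,1)$ is the target of the Einstein--Maxwell equations. The positive roots are $v_i\pm v_j$ for $i<j$, $v_i$ and $2v_i$, with multiplicities $2$, $2(p-q)$ and $1$. The compact dual is the Grassmannian of $q$-planes, and the numbers $\pi h_i$ are the principal angles between the base plane and its image under $S$. For generic data
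\[
\tfrac12>v_1>\dots>v_q>0,
\]
except at finitely many spikes, where $v_1$ is replaced by $1-v_1$.

The tables of multiplicities \cite[Ch.~X]{Hel} show that $m_\de>1$ exactly when $\fg$ is a complex Lie algebra or one of
\[
\mathfrak{so}(n,1)\ (n\ge3),\qquad\mathfrak{su}^*(2n),\qquad\mathfrak{sp}(p,q),\qquad\mathfrak e_{6(-26)},\qquad\mathfrak f_{4(-20)}.
\]
For these targets the generic singularity has no spikes at all. Every other target has stable spikes. This includes $E_{8(8)}/\mathrm{Spin}(16)$, the target of maximal supergravity. There $\cA$ is the fundamental domain of the Weyl group of $E_9$.

\subsection{Vacuum gravity in higher dimensions}

For $d\ge2$, the Gowdy metrics on $(0,\infty)\times\mathbb T^{d+1}$ are
\begin{equation}\label{eq:metric}
\mathbf g=\Omega^2(-dt^2+d\theta^2)+t^{2/d}\,(FF^T)_{ij}\,dz^idz^j,\qquad F(t,\theta)\in SL(d,\RR).
\end{equation}
Normalize the target metric by $|X|^2=\tr X^2$ on $\fp$. The vacuum equations are then \eqref{eq:wm} for $x=FK\in SL(d,\RR)/SO(d)$, together with
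\begin{equation}\label{eq:Omega}
t(\p_t\pm\p_\theta)\log\Omega^2=\tfrac1d-1+|u_\pm|^2 .
\end{equation}
The free data are periodic wave map data satisfying \eqref{eq:mom}, and one constant of integration. Let $v_i$ be the eigenvalues of $v(\theta_0)$, and put
\[
l_i=\frac1d-v_i,\qquad 2\kappa=\sum_il_i^2-1,\qquad p_0=\frac{\kappa}{\kappa+1},\qquad p_i=\frac{l_i}{\kappa+1}\quad(1\le i\le d).
\]
The numbers $p_0,\dots,p_d$ satisfy the Kasner relations $\sum p_a=\sum p_a^2=1$.

\begin{cor}
Every vacuum metric \eqref{eq:metric} is asymptotic, in each cone $|\theta-\theta_0|\le t$, to a Kasner metric with exponents $p_0,\dots,p_d$, with relative error $O(t^\ep)$. For an open dense set of data, $p_1,\dots,p_d$ are distinct at every $\theta_0$, and
\begin{equation}\label{eq:dhs}
p_0+p_i-p_j<1\qquad(1\le i,j\le d)
\end{equation}
except at finitely many spikes. For these data the Kretschmann scalar blows up along every past inextendible causal curve, and the spacetime has no $C^2$ extension.
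\end{cor}

The inequalities \eqref{eq:dhs} are those of the conditions of Demaret, Henneaux and Spindel \cite{DHS} that survive the symmetry. For $d=2$ the generic statement is due to Ringstr\"om \cite{R09}.

\begin{proof}
By Theorem \ref{thm:all} and \eqref{eq:Omega}, in the cone we have
\[
FF^T=g\,t^{-v}\big(I+O(t^\ep)\big)t^{-v}g^T,\qquad\Omega^2=Ct^{2\kappa}\big(1+O(t^\ep)\big).
\]
The errors may be differentiated with $t\p_t$ and $t\p_\theta$. This proves the first claim.

For the data of Theorem \ref{thm:main}, no difference $l_i-l_j$ with $i\neq j$ is an integer. Away from the spikes $l_i-l_j<1$, which is \eqref{eq:dhs} because $l_i=p_i/(1-p_0)$.

A Kasner metric has positive Kretschmann scalar unless it is flat. Since $p_0<1$, flatness would require $l$ to be a permutation of $(1,0,\dots,0)$, which is excluded. So in each cone the Kretschmann scalar is asymptotic to a positive multiple of $t^{-4(\kappa+1)}$, where $\kappa+1>1/2$. Every past inextendible causal curve lies in such a cone.

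If an extension existed, some timelike geodesic would leave the spacetime and reach a point of the extension \cite[Thm.~3.1]{Sb}. Curvature blow-up rules this out in the past. In the future we argue as in \cite{DR}. The Killing fields $\p_{z^i}$ are Jacobi fields along the geodesic, so they stay bounded in a parallel frame. Their Gram determinant $t^2$ is then bounded, whereas $t\to\infty$ along every future inextendible causal curve.
\end{proof}

\subsection{Summary and open questions}

For every noncompact symmetric target, the Kasner velocity of a Gowdy wave map is determined by two pieces of scattering data. The holonomy \eqref{eq:S} gives its continuous part, and the Birkhoff index gives its discrete part. Spikes are crossings of Birkhoff strata, and their codimensions are read off from the root system.

Several questions remain. Our remainder estimates involve only the scale-invariant derivatives, and we have not derived expansions to all orders. At resonant points the Kasner limit exists, but we have no uniform description of a neighborhood. Such points occur stably in one-parameter families of data, as do the strata of codimension two. Finally, the method depends on integrability. It does not reach the oscillatory singularities expected when the symmetry orbits are twisted or the symmetry is removed.

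\end{document}
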